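\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\mf}{\mathbf}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}

\title[Five minimal tori in every three-sphere]{Existence of five embedded minimal tori in three-spheres with arbitrary metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth Riemannian three-sphere contains at least five embedded minimal tori, as conjectured by B. White in 1989. No curvature or genericity assumption is made. The main step concerns a degenerate stable minimal sphere that locally maximizes area in its constant mean curvature foliation. Near such a sphere we construct infinitely many embedded minimal surfaces of every prescribed genus, by a gluing argument that is uniform in the number of sheets. When there is no such sphere, we find five tori by min-max theory in a region cut out by stable spheres.
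\end{abstract}

\maketitle

\section{Introduction}

The theorem of the three closed geodesics has two conjectural counterparts on a Riemannian three-sphere. Yau \cite{Yau} asked for four embedded minimal spheres, and White \cite{W89,W91} conjectured that there are always five embedded minimal tori. Five is the Lusternik--Schnirelmann number of $\mb{RP}^2\times\mb{RP}^2$, the space of Clifford tori. White proved his conjecture for nearly round metrics, and he found one torus when the Ricci curvature is positive.

Further progress came with the multiplicity one theorem of Wang--Zhou \cite{WZ1} for Simon--Smith min-max theory. In positive Ricci curvature, X. Li and Z. Wang \cite{LW} found four tori, and nine if the metric is also bumpy, while Chu and Y. Li \cite{CL} found five. Higher genus is treated in \cite{Chu,CLW1,CLW2} under the same curvature assumption. For an arbitrary metric, Simon--Smith \cite{Sm} produced one minimal sphere and Wang--Zhou \cite{WZ2} recently produced a second. We know of no earlier result that gives even one torus for every metric. Here we prove White's conjecture in full.

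\begin{theorem}\label{thm:main}
For every smooth Riemannian metric $g$ on $S^3$, there are at least five distinct embedded minimal tori in $(S^3,g)$.
\end{theorem}

A minimal sphere is \emph{degenerate stable} if the lowest eigenvalue of its Jacobi operator is zero. Such spheres are the reason why Theorem \ref{thm:main} cannot be obtained by approximation: the minimal tori of nearby metrics may collapse onto a multiple cover of one of them. We show that those degenerate spheres which cannot be cut away generate infinitely many other tori.

\begin{definition}\label{def:peak}
A \emph{degenerate peak} in a Riemannian three-manifold consists of a region foliated by constant mean curvature spheres $\{S_t\}_{t\in I}$ and a compact interval $P$ in the interior of $I$, possibly a point, such that
\begin{enumerate}
\item $P$ is a component of the set where $A(t):=\Area(S_t)$ attains its maximum $A^*$;
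\item $S_t$ is a degenerate stable minimal sphere for every $t\in P$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:peak}
Suppose that a Riemannian three-manifold contains a degenerate peak, and let $\fg\ge0$ be an integer. Then there are closed connected embedded minimal surfaces $\Sigma_n$ of genus $\fg$ and integers $m_n\to\infty$ such that
\[
0<\Area(\Sigma_n)-m_nA^*\to0 .
\]
Every neighborhood of $\bigcup_{t\in P}S_t$ contains $\Sigma_n$ for large $n$.
\end{theorem}

For example, the convex hypersurface $x_1^2+x_2^2+x_3^2+x_4^4=1$ of $\mb R^4$ contains embedded minimal surfaces of each fixed genus with arbitrarily large area. In positive Ricci curvature this is excluded by Choi--Schoen \cite{CS}.

\begin{definition}\label{def:core}
A \emph{core} of $(S^3,g)$ is the complement $N$ of the interiors of finitely many disjoint closed balls, possibly none, such that
\begin{enumerate}
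\item $\partial N$ is minimal, and a collar of $\partial N$ in $N$ is foliated by spheres whose mean curvature vectors, off $\partial N$, are nonzero and point toward $\partial N$;
\item the interior of $N$ contains no stable minimal sphere.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:core}
The interior of every core contains at least five embedded minimal tori.
\end{theorem}

Every Riemannian three-sphere contains a degenerate peak or a core (Proposition \ref{prop:dichotomy}), so these two theorems imply Theorem \ref{thm:main}.

Theorem \ref{thm:peak} is inspired by Hingston's theorem \cite{Hi} that certain degenerate closed geodesics force infinitely many others. It may also be compared with the iterated min-max scheme for spheres in \cite{WZ2}. Rotationally symmetric stacks of spheres appear in \cite{CD,BP}. Our gluing uses the Green's function ansatz of Kapouleas \cite{Kap}; see Wiygul \cite{Wi} for stacks with symmetry, Chu--Stern \cite{ChSt} for a variational treatment of doublings, and Traizet \cite{Tr} for the forces between necks. What is new here is that the number of sheets is unbounded, while neither symmetry nor nondegeneracy is available. Theorem \ref{thm:core} builds on the work of Chu--Li \cite{CL}. Passing to a core and attaching long cylinders is an idea of Song \cite{So}, used for minimal spheres in \cite{WZ1}.

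\subsection{Sketch of the proof}
Near a degenerate peak we take $m$ leaves at heights $t_1<\dots<t_m$ and join consecutive leaves by a catenoidal neck. In $\fg$ of the gaps we use two necks. We reduce the minimal surface equation to finding a critical point of a function
\[
\sum_iA(t_i)+W,\qquad W\asymp\sum_i\frac{d_i^2}{\log(1/d_i)},\qquad d_i=t_{i+1}-t_i ,
\]
of the heights and the positions of the necks. Since $A''=0$ on $P$, a very thin centered stack has area greater than $mA^*$. A stack that reaches down the sides of the peak has area less than $mA^*$ once $m$ is large. This gives a min-max problem with two parameters. Each double neck adds one more, the argument of a cross-ratio.

The main difficulty is to keep the critical point in the range where the gluing is valid. A long chain of necks can be almost balanced with its necks very close together, as in Riemann's minimal surfaces. Such a chain is under compression and buckles in many directions, so the Morse index bound excludes it. The ratios of consecutive gaps are controlled by a discrete Harnack inequality. The function $A$ may vanish to infinite order and oscillate near $P$, and this is handled by the choice of $m$ and of the range of heights.

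Given a core, we close it up with long, slowly narrowing tubes. The $9$-parameter family of Chu--Li can be deformed so that its area is bounded independently of the length of the tubes. Minimal surfaces of bounded area and genus then stay inside the core, where a Lusternik--Schnirelmann argument applies.

\subsection{Outline of the paper}
Section \ref{sec:prelim} states the results that we quote. Theorem \ref{thm:core} is proved in Section \ref{sec:core}. Section \ref{sec:glue} contains the gluing construction, and Section \ref{sec:reduced} the proof of Theorem \ref{thm:peak}. These two sections do not use Simon--Smith theory. Section \ref{sec:final} completes the proof of Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

Minimal surfaces are closed, connected and embedded. Cohomology has $\mb Z_2$ coefficients.

\subsection{Stable spheres}\label{ss:stable}
Stable minimal spheres in $(S^3,g)$ have uniformly bounded second fundamental form \cite{Sch}. We also use the following compactness theorem.

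\begin{theorem}[\cite{CS,W87}]\label{thm:cpt}
Let $\Gamma_n$ be minimal spheres or tori of bounded area for metrics $g_n$ on an open subset of $S^3$. Suppose that $g_n$ converges smoothly and that the $\Gamma_n$ stay in a compact set. Then a subsequence converges either smoothly with multiplicity one, or with higher multiplicity to a stable minimal sphere.
\end{theorem}

Let $\Sigma$ be a degenerate stable sphere. Its Jacobi operator is positive on functions of mean zero. By the implicit function theorem, a neighborhood of $\Sigma=S_0$ is foliated by spheres $S_t$ of constant mean curvature $\kappa(t)$, and every constant mean curvature sphere $C^{2,\alpha}$-close to $\Sigma$ is a leaf. Following the orthogonal trajectories, we write $S_t=S\times\{t\}$ and
\begin{equation}\label{eq:fol}
g=\varphi^2dt^2+h_t,\qquad A'(t)=\kappa(t)\int_{S_t}\varphi,\qquad \mc L_t\varphi=\kappa'(t),
\end{equation}
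where $\mc L_t=-\Delta-|\mathrm{II}|^2-\mathrm{Ric}(\nu,\nu)$ is the Jacobi operator of $S_t$. Hence a minimal leaf is degenerate stable if $A''=0$ there, and unstable if $A''<0$.

On an interval where $A$ is constant, the leaves are degenerate stable and have the same area. By the curvature bound, the foliation extends past the ends of such an interval. In $S^3$ the enclosed volume is strictly monotone in $t$. So $\Sigma$ belongs to a maximal compact interval of minimal leaves, possibly a single leaf, and the foliation is defined on a neighborhood of it. We call this interval the \emph{plateau} of $\Sigma$.

\subsection{Notations in min-max theory}
We use the setting of \cite{CL,CLW1}. A \emph{punctate surface} is a closed set of finite area in $S^3$ which is a smooth embedded surface outside a finite set, and which, after its isolated points are discarded, is the common boundary of two complementary open sets, its \emph{sides}. Its genus is the total genus that remains after very small balls about the singular points are removed.

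A \emph{family} $\Phi$ on a finite cubical complex $X$ assigns to each $x\in X$ a punctate surface of genus at most one, subject to three conditions. The area is continuous. The set $\{(x,p):p\in\Phi(x)\}$ is closed. As $x\to x_0$, $\Phi(x)\to\Phi(x_0)$ smoothly away from a finite set, whose cardinality is bounded independently of $x_0$. Such a family is continuous as a map into the mod $2$ cycles with the $\mf F$-metric, the sum of the flat and varifold distances. We write $\bar\lambda$ for the generator of $H^1$ of the space of cycles.

A \emph{deformation} of $\Phi$ is a family $H$ on $[0,1]\times X$ with $H(0,\cdot)=\Phi$ such that the genus of $H(s,x)$ is nonincreasing in $s$. We also call $H(1,\cdot)$ a deformation of $\Phi$. It is an \emph{isotopy} if it is induced by ambient isotopies depending continuously on $x$. The \emph{width} $\mf L(\Phi)$ is the infimum of $\max_X\Area$ over all isotopies of $\Phi$.

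\subsection{Deformation and interpolation theorems}
The next three theorems require no curvature assumption. The first combines Simon--Smith theory, the genus bound \cite{Ket} and the multiplicity one theorem \cite[Theorem 7.3]{WZ1}. For punctate surfaces see \cite[Section 2]{CL}; compare also \cite[Theorems 2.6 and 2.7]{LW}.

\begin{theorem}\label{thm:minmax}
Let $\Phi$ be a family of genus at most $\fg\in\{0,1\}$ with $L=\mf L(\Phi)>0$. Let $\mc W_L$ be the set of varifolds $\sum k_j|\Gamma_j|$ of mass $L$, where the $\Gamma_j$ are disjoint minimal surfaces, $k_j\in\mb N$, and $\sum k_j\operatorname{genus}(\Gamma_j)\le\fg$.
\begin{enumerate}
\item Some element of $\mc W_L$ has $k_j=1$ for every unstable $\Gamma_j$.
\item Suppose that $\mc W_L$ consists of finitely many connected surfaces of multiplicity one. For every $r>0$ there are $\eta>0$ and an isotopy $\Phi'$ of $\Phi$ such that every $\Phi'(x)$ of area at least $L-\eta$ is within $\mf F$-distance $r$ of one of these surfaces.
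\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Propositions 6.1 and 6.2]{CLW1}, see also \cite[Proposition 8.1]{CL}}]\label{thm:pinch}
Fix bounds for the number of singular points and for the dimension of the cube containing the parameter space. Given a smooth embedded sphere $\Gamma$ and $\eps>0$, there is $r>0$ with the following properties.
\begin{enumerate}
\item A family within $\mf F$-distance $r$ of $\Gamma$ has a deformation to a family of genus zero which stays within $\mf F$-distance $\eps$ of $\Gamma$.
\item A family with all areas less than $r$ has a deformation to a family of genus zero.
\end{enumerate}
\end{theorem}

Isotopies and subdivisions do not affect the two bounds in this statement.

\begin{theorem}[{\cite{W94}, \cite[Theorem 6.1]{MN21}}]\label{thm:local}
Let $\Gamma$ be a nondegenerate minimal surface of index $k\ge1$. There is a smooth family of diffeomorphisms $\{F_v\}_{v\in\overline B^k}$, with $F_0=\mathrm{id}$, such that $v\mapsto\Area(F_v\Gamma)$ has negative definite Hessian and is maximal at $0$, and
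\[
\max_v\Area(F_v\Gamma')\ge\Area(\Gamma)
\]
for all cycles $\Gamma'$ sufficiently close to $\Gamma$ in the flat metric.
\end{theorem}

\subsection{A 9-parameter family}
The following family is built from the canonical family of Marques--Neves \cite{MN14}.

\begin{theorem}[{Chu--Li \cite[Sections 1.2 and 3]{CL}}]\label{thm:family}
There are a family $\Psi$ on a complex $Y$ and classes $\gamma_1,\dots,\gamma_4\in H^1(Y)$ such that, with $\lambda=\Psi^*\bar\lambda$,
\begin{enumerate}
\item $\lambda^5\gamma_1\gamma_2\gamma_3\gamma_4\ne0$;
\item every loop in the set where $\Psi$ has genus one can be homotoped, within that set, into a copy of $\mb{RP}^2\times\mb{RP}^2$ that parametrizes the Clifford tori.
\end{enumerate}
Moreover, $(\Phi^*\bar\lambda)^5=0$ for every family $\Phi$ of genus zero.
\end{theorem}

The next lemma is also due to Chu--Li. We include a proof because our tori might be knotted.

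\begin{lemma}\label{lem:mark}
For every smooth embedded torus $T\subset S^3$ there is $r>0$ such that the following holds. If $C\subset Y$ is a subcomplex and some deformation of $\Psi|_C$ ends within $\mf F$-distance $r$ of $T$, then every class in $H^1(Y)$ vanishes on $C$.
\end{lemma}

\begin{proof}
The rank of the linking pairing between $1$-cycles in the two sides of a punctate surface equals its genus. Indeed, surgery in small balls about the singular points bounds the rank by the genus, and two curves on the surface that meet once can be pushed off to a linked pair.

In genus one, consider pairs $(\sigma,\sigma')$ of cycles in opposite sides with $\operatorname{lk}(\sigma,\sigma')>0$. Call two pairs equivalent if $\sigma_1,\sigma_2$ lie in the same side and $\operatorname{lk}(\sigma_1,\sigma_2')>0$. There are four classes, which we call \emph{markings}. Linked pairs persist under small changes of the parameter. So the markings form a four-sheeted covering of the genus one locus of any family. A marking of a Clifford torus is an oriented core circle. Hence over $\mb{RP}^2\times\mb{RP}^2$ this covering is the space $S^2\times S^2$ of oriented planes in $\mb R^4$, which is simply connected.

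Choose positively linked solid tori $D^2\times S^1$ on opposite sides of $T$. Suppose that $\Gamma'$ is $\mf F$-close to $T$. Then it has little area in these solid tori, and its sides are close in volume to those of $T$. So more than nine tenths of the circles $\{y\}\times S^1$ in the first solid torus lie in one side of $\Gamma'$, and more than nine tenths of those in the second lie in the other side. Thus $\Gamma'$ has genus one, and these circles determine a marking that varies continuously in families.

Since genus does not increase, the whole deformation of $\Psi|_C$ has genus one. The covering therefore has a section over $C$. By Theorem \ref{thm:family}(2), every loop in $C$ is contractible in $Y$.
\end{proof}

\section{Relative min-max theory in a core}\label{sec:core}

\subsection{Lusternik--Schnirelmann theory}
We first recast the argument of \cite{CL} so that it applies below an area bound. As in \cite{LW}, we work relative to surfaces of genus zero.

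\begin{proposition}\label{prop:LS}
Let $g$ be a metric on $S^3$, and suppose that $\Psi$ has a deformation with all areas less than $\Lambda$. Suppose also that
\begin{enumerate}
\item there are finitely many minimal spheres and tori of area at most $\Lambda$;
\item the spheres among them are nondegenerate and unstable;
\item the set $\mc A$ of their areas contains no number $k\Area(\Gamma)$ with $k\ge2$ and $\Gamma$ one of these spheres.
\end{enumerate}
Then at least five of these surfaces are tori.
\end{proposition}

\begin{proof}
A minimal sphere $\Gamma$ of area at most $\Lambda$ meets every other minimal surface. Otherwise we could minimize area in its isotopy class in the region between the two \cite{MSY}. This would give a stable sphere of area at most $\Lambda$. Hence for $L\le\Lambda$ the elements of $\mc W_L$ have connected support. By Theorem \ref{thm:minmax}(1), every width $L\in(0,\Lambda]$ lies in $\mc A$. By (3), Theorem \ref{thm:minmax}(2) applies to it.

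For $0\le p\le4$, a \emph{triple of order $p$} consists of subcomplexes $X,D$ of a subdivision of $Y$ and a family $\Phi$ on $X\cup D$ such that
\begin{itemize}
\item $\Phi|_X$ is a deformation of $\Psi|_X$, and $\Phi|_D$ has genus zero;
\item $\Phi^*\bar\lambda=\lambda$ and $\lambda^5\gamma_1\cdots\gamma_p\ne0$ on $X\cup D$.
\end{itemize}
Any deformation of $\Phi|_X$ extends over $D$ through surfaces of genus zero, by retracting $[0,1]\times D$ onto $(\{0\}\times D)\cup([0,1]\times(D\cap X))$. It therefore yields another triple of order $p$. Let $\mf L_p<\Lambda$ be the infimum of $\max_X\Area(\Phi)$ over triples of order $p$. We show that each $\mf L_p$ is the area of a minimal torus, and that $\mf L_{p-1}<\mf L_p$.

Choose a triple of order $p$ whose maximum is less than $\Lambda$ and less than every element of $\mc A$ exceeding $\mf L_p$. If $X$ were empty or $\mf L(\Phi|_X)=0$, Theorem \ref{thm:pinch}(2) would give a family of genus zero with $\lambda^5\neq0$, contrary to Theorem \ref{thm:family}. Hence $L:=\mf L(\Phi|_X)\in\mc A$, and so $L=\mf L_p$.

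Write $\mc W_L=\{\Gamma_1,\dots,\Gamma_l\}$. Apply Theorem \ref{thm:minmax}(2) with $r$ small, and subdivide $X$ finely. Let $X'$ be the union of the closed cells on which the area is less than $L$. The other cells form disjoint subcomplexes $C_1,\dots,C_l$. These have disjoint neighborhoods $\hat C_j$, also subcomplexes, on which $\Phi$ is $r$-close to $\Gamma_j$.

Suppose that $\Gamma_j$ is a sphere. Let $F_v$ be given by Theorem \ref{thm:local}. Choose $\eps$ so that $\Area(F_v\Gamma')<L$ whenever $|v|=1$ and $\mf F(\Gamma',\Gamma_j)\le\eps$. For $r$ small, Theorem \ref{thm:pinch}(1) provides a deformation $H$ on $\hat C_j$. For $x\in\hat C_j$ the function $v\mapsto\Area(F_v\Phi(x))$ is strictly concave. Its maximum is at least $L$ and is attained at a point $v_x$ depending continuously on $x$. Thus $|v_x|\ge\eps'>0$ on $X'\cap\hat C_j$. Take cutoff functions $\chi_1,\chi_2$ supported in the interior of $\hat C_j$, with $\chi_2=1$ on $C_j$ and $\chi_1=1$ on $\spt\chi_2$. Deform $\Phi$ to
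\[
x\mapsto F_{u(x)}\big(H(\chi_2(x),x)\big),\qquad u(x)=-\chi_1(x)\frac{v_x}{\max(|v_x|,\eps')}.
\]
The new family has genus zero on $C_j$. Its area on $X'$ is still less than $L$. This follows from concavity where $\chi_2=0$, and from $|u|=1$ where $\chi_2>0$.

Do this for every sphere $\Gamma_j$. Let $D'$ be the union of $D$ and the corresponding $C_j$, and let $C$ be the union of the remaining $C_j$. If $C$ were empty, $(X',D',\Phi)$ would contradict the definition of $\mf L_p$. So some $\Gamma_j$ is a torus. If $p\ge1$, then $\gamma_p|_C=0$ by Lemma \ref{lem:mark}. It follows that $\lambda^5\gamma_1\cdots\gamma_{p-1}\ne0$ on $X'\cup D'$. Hence $\mf L_{p-1}<\mf L_p$.
\end{proof}

\subsection{Closing up a core}
Let $N$ be a core. We describe a construction at one component of $\partial N$ and perform it at each. If $\partial N=\emptyset$, put $(M_n,g_n)=(S^3,g)$.

Write the collar as $S\times[-1,0]$, with $S\times\{0\}\subset\partial N$ and $g=\varphi^2dt^2+e^wk_t$. Here all $k_t$ have the same area form, $w=\partial_tw=0$ at $t=0$, and $\partial_tw<0$ for $t<0$. Extend $\varphi$ and $k_t$ smoothly to all $t\ge-1$, keeping the area form, so that for $t\ge1$ we have $\varphi=1$ and $k_t$ is a fixed round metric. Put
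\[
w_n=\chi(nt)\,w-\beta_n(t).
\]
The function $\chi$ is nonincreasing, equals $1$ on $(-\infty,-1]$, and vanishes on $[-\frac12,\infty)$. The function $\beta_n$ vanishes for $t\le-1/n$, has $\beta_n'>0$ for $t>-1/n$, and satisfies $\|\beta_n\|_{C^2}\to0$.

Use the metric $\varphi^2dt^2+e^{w_n}k_t$ on $S\times[-1,n]$. Close the end with a rotationally symmetric ball, uniformly bi-Lipschitz to a hemisphere, whose concentric spheres are strictly mean convex. We obtain a three-sphere $(M_n,g_n)$ with the following properties.
\begin{itemize}
\item Each ball $\{t\ge-1\}$ is foliated, off its center, by strictly mean convex spheres.
\item The $g_n$ are uniformly bounded in $C^2$ on $\{t\le n\}$, and $g_n\to g$ smoothly on compact subsets of the interior of $N$.
\item $g_n\to g_\infty$ in $C^1_{loc}$, where $g_\infty=g$ on $N$, and $g_\infty$ is smooth with minimal leaves on $\{t\ge0\}$.
\end{itemize}
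These properties persist if each $g_n$ is perturbed by a sufficiently small amount. The next two lemmas allow such perturbations.

\begin{lemma}\label{lem:confine}
Let $\Gamma_n\subset(M_n,g_n)$ be minimal spheres or tori of bounded area. Then a subsequence converges smoothly, with multiplicity one, to a minimal surface in the interior of $N$.
\end{lemma}

\begin{proof}
By the maximum principle, $\Gamma_n$ is not contained in a ball $\{t\ge-1\}$. The monotonicity formula gives a uniform lower bound for the area ratios of $\Gamma_n$. Since $\Gamma_n$ is connected, it stays in a fixed compact set. By the Gauss equation and Gauss--Bonnet, its second fundamental form is bounded in $L^2$, also with respect to a fixed smooth metric. So a subsequence converges to an integral varifold $V$, stationary for $g_\infty$, and $\Gamma_n\to\spt V$ in the Hausdorff distance. In particular $\spt V$ is connected and is not contained in $\{t>-1\}$.

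Suppose that the maximum $t_0$ of $t$ on $\spt V$ in some end is nonnegative. The leaf $\{t=t_0\}$ is minimal, and near it $g_\infty$ is smooth on $\{t\le t_0\}$. By the strong maximum principle for stationary integral varifolds \cite{SW,W10}, this leaf is a connected component of $\spt V$. This is a contradiction. Hence $\spt V$ lies in the interior of $N$, where there are no stable spheres. Now apply Theorem \ref{thm:cpt}.
\end{proof}

\begin{lemma}\label{lem:area}
There is $\Lambda$, independent of $n$, such that under a suitable identification $M_n\cong S^3$ some isotopy of $\Psi$ has all $g_n$-areas less than $\Lambda$.
\end{lemma}

\begin{proof}
Regard $\Psi$ as a family in $M_2$. Up to uniformly bi-Lipschitz changes, $M_n$ is obtained by stretching $S\times[1,2]$ to $S\times[1,n]$. Each $\Psi(x)$ is nowhere dense and the family is closed. So there are a finite open cover $\{O_j\}$ of $Y$, discs $B_j\subset S$, and disjoint intervals $I_j\subset(1,2)$ such that $\Psi(x)$ misses $B_j\times I_j$ for $x\in O_j$.

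Let $\{\zeta_j\}$ be a subordinate partition of unity. Let $b_j\ge0$ be a bump function in $I_j$ with integral one. Let $\theta_j(x,t)\in[0,1]$ be supported in $O_j\times I_j$ and equal to $1$ on $\spt\zeta_j\times\spt b_j$. On $S\times I_j$ use a stereographic coordinate $y$ in which the center of $B_j$ is $\infty$, and apply to $\Psi(x)$ the diffeomorphism
\[
(y,t)\mapsto\big((1-(1-\tfrac1n)\theta_j(x,t))\,y,\;t\big).
\]
Its differential is bounded on $\Psi(x)$ independently of $n$, because $y$ is bounded there. Then stretch $t$ by the map $[1,2]\to[1,n]$ with derivative $1+(n-2)\sum_j\zeta_j(x)b_j(t)$. Wherever this derivative exceeds $1$, the composite map has singular values at most $C/n$, $C/n$ and $Cn$. So it multiplies areas by a bounded factor. These maps are isotopic, continuously in $x$, to one fixed diffeomorphism $M_2\to M_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
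Suppose that $T_1,\dots,T_k$, with $k\le4$, are all the minimal tori in the interior of $N$. Let $\Lambda$ be given by Lemma \ref{lem:area}. By Theorem \ref{thm:cpt}, a small closed neighborhood $\mc N$ of $\bigcup T_j$ contains no minimal sphere of area at most $\Lambda$. Put $U=\operatorname{int}N\setminus\mc N$.

Replace $g_n$ by $e^{2u_n}g_n$, where $u_n$ is very small and generic among smooth functions vanishing outside $U$. A nonzero Jacobi field cannot vanish on an open set. So White's transversality theorem \cite{W91} shows that all minimal spheres meeting $U$ are then nondegenerate; compare \cite[Proposition 6.1]{CL}. Nondegenerate spheres lie on countably many smooth branches. The differentials $\dot u\mapsto2\int_\Gamma\dot u$ of the areas of distinct spheres meeting $U$ are linearly independent, while the areas of the $T_j$ do not change. We may therefore also assume that no proper integer multiple of the area of such a sphere equals the area of another one or of some $T_j$.

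Let $n$ be large. By Lemma \ref{lem:confine}, every $g_n$-minimal torus of area at most $\Lambda$ lies in $\mc N$, where $g_n=g$. So it is one of the $T_j$. By the same lemma, every $g_n$-minimal sphere of area at most $\Lambda$ meets $U$ and is unstable. These spheres are nondegenerate, and hence finite in number by Theorem \ref{thm:cpt}. Proposition \ref{prop:LS} now gives five tori, a contradiction.
\end{proof}

\section{Stacks of spheres and the reduced area}\label{sec:glue}

Fix a degenerate peak and a genus $\fg$. Write the metric as in \eqref{eq:fol}. After shrinking $I$, we may assume that $I$ is compact and that every $\mc L_t$ is positive on functions of mean zero. All heights below lie in a fixed compact neighborhood of $P$ in the interior of $I$. Put
\[
K=30\max\varphi^2/\min\varphi^2 .
\]

\subsection{Configurations}
Let $m\ge100(\fg+1)^2$. We use $m$ \emph{sheets}, and \emph{gap} $i$ lies between sheets $i$ and $i+1$. The gaps numbered $100(\fg+1)j$, $1\le j\le\fg$, contain two \emph{necks}, called \emph{twins}. Every other gap contains one neck. Let $i(e)$ be the gap containing the neck $e$.

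A \emph{configuration} $\xi=(t,q)$ consists of heights $t_1<\dots<t_m$ and a point $q_e\in S$ for each neck. Put
\[
d_i=t_{i+1}-t_i,\quad L_i=\log(1/d_i),\quad d_e=d_{i(e)},\quad L_e=L_{i(e)},\quad \varphi_e=\varphi(q_e,t_{i(e)}).
\]
An \emph{ordinary edge} is a pair of necks in gaps $i-1$ and $i$. A \emph{twin edge} is a pair of twins in gap $i$. In both cases its \emph{length} is $\ell_{ee'}=\dist_{h_{t_i}}(q_e,q_{e'})$. Given a small constant $d_*$, we call $\xi$ \emph{admissible} if
\begin{gather}
d_i\le d_*,\qquad d_{i\pm1}\le Kd_i,\label{eq:adm1}\\
\ell_{ee'}\ge L_i^{-3}\ \text{ for ordinary edges},\qquad \ell_{ee'}\ge L_i^{-4}\ \text{ for twin edges}.\label{eq:adm2}
\end{gather}

Constants $c,C$ never depend on $m$ or $\xi$. The symbol $o(1)$ denotes a quantity that tends to zero with $\max d_i$, uniformly in $m$. The letters $d,L,\tau$ without an index refer to the part of the stack under discussion. Shifting the index by a bounded amount changes them by a bounded factor. We set $d_m=d_{m-1}$.

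\begin{proposition}\label{prop:reduce}
If $d_*$ is small, independently of $m$, then there are smooth functions $W$ and $\tau_e=(1+o(1))\varphi_ed_e/(2L_e)$, defined near the set of admissible configurations, with the following properties.
\begin{enumerate}
\item Let $\xi$ be a critical point of $F=\sum_iA(t_i)+W$. Then there is a minimal surface of genus $\fg$ and area $F(\xi)$ in $S\times[t_1-d_1,t_m+d_m]$.
\item $c\sum d_i^2/L_i\le W\le C\sum d_i^2/L_i$.
\item For variations of the heights, $dW=\sum f_i\dot d_i+\sum\rho_i\dot t_i$, where
\[
f_i=(1+o(1))\,2\pi\sum_{i(e)=i}\varphi_e\tau_e,\qquad |\rho_i|\le C\tau d .
\]
\item At a given $\xi$, freeze the $\tau_e$ and put
\[
W_{\log}=-2\pi\sum_{\rm ordinary}\tau_e\tau_{e'}\log\ell_{ee'}+4\pi\sum_{\rm twin}\tau_e\tau_{e'}\log\ell_{ee'},
\]
summing over the edges of length at most $1/L$ at $\xi$. Then $|\nabla_{q_e}(W-W_{\log})|\le C\tau^2L$. If a vector $v$ moves only a bounded number of consecutive necks, and all edges at these necks have length at least $\ell$, then
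\[
|\nabla^2(W-W_{\log})(v,v)|\le C\tau^2\Big(L^2+\frac1{L\ell^2}\Big)|v|^2 .
\]
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section. Gaps that are far apart may have very different sizes, so all estimates must be local along the stack. A \emph{weight} is a positive sequence $\omega_i$ with $\omega_{i\pm1}\le K^{10}\omega_i$. For a tangent vector $v=(\dot t,\dot q)$ put
\[
|v|_i=|\dot t_i|+\frac{|\dot d_i|}{d_i}+\sum_{i(e)=i}|\dot q_e|,\qquad \bar v_i=\max_jK^{-4|i-j|}|v|_j .
\]
We say that a quantity attached to level $i$ is $O^*(d^a)$ if, for $j=0,1,2$, its $j$-th derivative at $\xi$ along the geodesic with velocity $v$ is at most $CL_i^Cd_i^a\bar v_i^{\,j}$. Geodesics and Hessians refer to a fixed product metric on the space of configurations.

\subsection{The initial surfaces}
Let $G_t(\cdot,q)$ be the function of mean zero on $S_t$ with $\mc L_tG_t(\cdot,q)=\delta_q+\text{const}$. It is symmetric. Near the diagonal,
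\begin{equation}\label{eq:green}
2\pi G_t=-U_t\log\dist_{h_t}+R_t,\qquad U_t=1+O(\dist_{h_t}^2),
\end{equation}
where $U$ and $R$ are smooth in all variables. Let $\epsilon_{ie}=1$ if $i=i(e)$, let $\epsilon_{ie}=-1$ if $i=i(e)+1$, and let $\epsilon_{ie}=0$ otherwise. For necks $e,e'$ on sheet $i$, put $\hat G^i_{ee'}=2\pi G_{t_i}(q_e,q_{e'})$ if $e\ne e'$, and $\hat G^i_{ee}=R_{t_i}(q_e,q_e)$. The symmetric matrix
\[
\Gamma_{ee'}=\sum_i\epsilon_{ie}\epsilon_{ie'}\hat G^i_{ee'}
\]
couples only necks on a common sheet. By \eqref{eq:adm2} its entries are $O(\log L)$. We define the neck sizes by the \emph{matching equations}
\begin{equation}\label{eq:match}
\varphi_ed_e=2\tau_e\log(2/\tau_e)+(\Gamma\tau)_e .
\end{equation}
The map $\tau_e\mapsto(\varphi_ed_e-(\Gamma\tau)_e)/(2\log(2/\tau_e))$ is a contraction of the box $\frac12\le 2L_e\tau_e/(\varphi_ed_e)\le2$ in the corresponding weighted supremum norm. So there is a unique solution in this box, and $\tau_e=(1+o(1))\varphi_ed_e/(2L_e)$. The linearization of \eqref{eq:match} is
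\begin{equation}\label{eq:B}
\mathsf B=\operatorname{diag}\big(2\log(2/\tau_e)-2\big)+\Gamma=\operatorname{diag}(2L_e)\,(\mathrm{Id}+o(1)).
\end{equation}
The last equality holds in the supremum norm with any weight. Differentiating \eqref{eq:match} gives $\tau_e=O^*(d)$.

Near sheet $i$ we use the height coordinate
\[
z_i(x,t)=\int_{t_i}^t\varphi(x,t')\,\frac{dA_{t'}}{dA_{t_i}}(x)\,dt' ,
\]
in which the volume form is $dz_i\,dA_{t_i}$. Consider the graph
\[
z_i=n_i:=2\pi\sum_e\epsilon_{ie}\tau_eG_{t_i}(\cdot,q_e),\qquad\text{and put}\quad N_{ie}=\sum_{e'}\epsilon_{ie'}\tau_{e'}\hat G^i_{ee'} .
\]
For a neck $e$ in gap $i$, define $t_e$ by $\varphi_e(t_e-t_i)=\tau_e\log(2/\tau_e)+N_{ie}$. Near it we use $h_{t_i}$-normal coordinates $x$ centered at $q_e$, together with $z=\varphi_e(t-t_e)$. In these coordinates $g$ has bounded derivatives and differs from the Euclidean metric by $O(|x|+|z|+d)$. For $j=i,i+1$ and $\tau_e\le|x|\le L^{-5}$,
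\begin{equation}\label{eq:n}
n_j=-\epsilon_{je}\tau_e\log|x|+N_{je}+O^*(d|x|).
\end{equation}
Since $N_{ie}-N_{i+1,e}=(\Gamma\tau)_e$, equation \eqref{eq:match} shows that the two graphs are
\begin{equation}\label{eq:ends}
z=\mp\tau_e\log(2|x|/\tau_e)+O^*(d|x|).
\end{equation}
On the annulus $d_e^{2/3}\le|x|\le2d_e^{2/3}$ they differ by $O^*(d^{5/3})$ from the two ends of the catenoid
\[
x=\tau_e\cosh s\,(\cos\theta,\sin\theta),\qquad z=\tau_es .
\]
We use the catenoid inside this annulus and the graphs outside it, and interpolate with a cutoff function. The result is a closed connected surface $M=M(\xi)$ of genus $\fg$. The waists $s=0$ cut it into pieces $M_1,\dots,M_m$. On $M_i$, let $r\ge c\tau$ be the horizontal distance to the nearest neck of sheet $i$. H\"older norms on $M$ are taken at scale $r$.

To differentiate in $\xi$ we identify nearby surfaces as follows. Where $|x|\le L^{-5}$ we keep $x/\tau_e$ fixed, using a smoothly varying frame at $q_e$. Where $r\ge2L^{-5}$ we keep the projection to $S$ fixed. In between we interpolate. For functions on $M$, the symbol $O^*$ includes the same bounds for the scale-invariant derivatives $(r\nabla)^l$, up to the finite order needed. With this identification, differentiation in $\xi$ multiplies $x$, $\tau$ and $d$ by $O^*(1)$, and it acts boundedly on the metric coefficients and on the smooth functions in \eqref{eq:green}. So it does not lower the order of any Taylor remainder in \eqref{eq:n}, in \eqref{eq:ends}, or in what follows.

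Choose the unit normal $\nu$ of $M$ so that $(-1)^i\nu$ points upward on $M_i$. Let $H$ be the mean curvature, with the sign for which the first variation of area is $\int HV$ for normal velocity $V$. Let $Z_i$ be supported in $M_i$, equal to $(-1)^i$ outside the gluing annuli, and cut off to zero across them. Let $Y_e$ be the horizontal part of the Euclidean normal of the catenoid $e$, multiplied by a fixed nonnegative bump function of $s$ supported in $|s|<1$.

\begin{lemma}\label{lem:initial}
The surface $M$ is embedded. There are constants $\kappa_i$ such that
\begin{gather}
r^2\Big(H-\sum\kappa_iZ_i\Big)=O^*(d^{4/3}),\label{eq:H}\\
\Area(M)=\sum_iA(t_i)+\pi\sum_e\tau_e(\varphi_ed_e-\tau_e)+\sum_iO^*(d_i^{7/3}).\label{eq:area}
\end{gather}
\end{lemma}

\begin{proof}
Each $M_i$ is a vertical graph on which $-(\frac12+o(1))d_{i-1}\le t-t_i\le(\frac12+o(1))d_i$, where $d_0=d_1$. So only consecutive pieces could meet. At distance at least $L^{-5}$ from the necks in gap $i$, we have $n_i\le C\tau\log L$ and $n_{i+1}\ge-C\tau\log L$. There the heights of $M_i$ and $M_{i+1}$ differ by at least $d_i/2$. For $d^{2/3}\le|x|\le L^{-5}$, the error in \eqref{eq:ends} is at most $C(\tau L^4|x|+d^2)=o(\tau)$. Thus the pieces are at least $c\tau$ apart outside the catenoids, and $M$ is embedded.

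Let $\kappa_i=\kappa(t_i)+\mc L_{t_i}n_i$, which is constant away from the poles. Outside the gluing annuli, $H-\kappa_iZ_i$ is the quadratic remainder of a quasilinear operator, so it is $O^*(d^2/r^3)$. For $|x|\le2d^{2/3}$ we have $|\mathrm{II}|=O^*(d/r^2)$, and comparison with the Euclidean catenoid gives $H=O^*(1)$. This proves \eqref{eq:H}.

For the area, write $r_e=d_e^{2/3}$. By \eqref{eq:fol}, the area density of a graph $z_i=n$ with respect to $dA_{t_i}$ is
\[
1+\kappa n+\tfrac12\big(\varphi^2|\nabla(n/\varphi)|^2+\kappa'n^2/\varphi\big)+O\big((|n|+|\nabla n|)^3\big).
\]
Integrate this outside the discs $|x|\le r_e$. The interpolation changes the integral by $O^*(d^{8/3})$. The cubic term contributes $O^*(d^{7/3})$. So does the linear term, because $n_i$ has mean zero. The quadratic term is half the quadratic form of $\mc L_{t_i}$. Integrating by parts and using \eqref{eq:n}, it contributes
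\[
\sum_e\big(\pi\tau_e^2\log(1/r_e)+\pi\epsilon_{ie}\tau_eN_{ie}\big)+O^*(d^{8/3}),
\]
where the sum is over the necks of sheet $i$.

On a half catenoid $|x|\le r_e$, split the area element into the pullback of $dA_t$ and an excess. The first part integrates to the area of the disc $|x|\le r_e$ in $S_{t_i}$, minus $\pi\tau_e^2$, plus $O^*(dr_e^2)$. The metric has no mixed terms, so the excess is $1+O^*(r_e)$ times its Euclidean value. The Euclidean excess integrates to $\pi\tau_e^2(\log(2r_e/\tau_e)+\frac12)+O^*(d^{8/3})$. Altogether,
\[
\Area(M_i)=A(t_i)+\sum_e\Big(\pi\tau_e^2\big(\log(2/\tau_e)-\tfrac12\big)+\pi\epsilon_{ie}\tau_eN_{ie}\Big)+O^*(d^{7/3}).
\]
Summing over $i$ and using \eqref{eq:match} gives \eqref{eq:area}.
\end{proof}

\subsection{The linearized equation}
Let $\mc L$ be the Jacobi operator of $M$.

\begin{lemma}\label{lem:linear}
For every $u\in C^{0,1/2}(M)$ there are unique $w\in C^{2,1/2}(M)$, $a_i\in\mb R$ and $b_e\in\mb R^2$ such that
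\begin{gather}
r^2\Big(\mc Lw-\sum a_iZ_i-\sum\tau_e^{-2}b_e\cdot Y_e\Big)=u,\notag\\
\int_MZ_iw=0,\qquad \int Y_ew\,ds\,d\theta=0.\label{eq:orth}
\end{gather}
If $\omega$ is a weight and $\|u\|_{C^{0,1/2}(M_i)}\le\omega_i$ for all $i$, then $\|w\|_{C^{2,1/2}(M_i)}$, $|a_i|$, and $|b_e|$ for $i(e)=i$ are at most $CL_i^C\omega_i$.
\end{lemma}

\begin{proof}
The problem is Fredholm of index zero. So it suffices to construct an approximate solution, linear in $u$ and independent of $\omega$, which satisfies \eqref{eq:orth} and the stated bounds and leaves an error of norm at most $\omega_i/2$. In this proof, $\tilde O(d^a)$ means bounded by $CL^Cd^a\omega$. Split $u=u'+u''$, with $u'$ supported in $r\le2d^{5/6}$ and $u''$ supported in $r\ge d^{5/6}$.

\emph{Necks.} On the complete catenoid $e$, solve
\[
-(\partial_s^2+\partial_\theta^2+2\operatorname{sech}^2s)\,w_e'=u'+\cosh^2\!s\;b_e\cdot Y_e
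\]
by separating variables. On the modes $|k|\ge2$ the operator is coercive, and the solution decays at least like $e^{-|s|}$ beyond the support of the right side. For $|k|=1$, choose $b_e$ to make the right side orthogonal to $e^{\pm i\theta}\operatorname{sech}s$. Variation of parameters then gives a solution with the same decay, which we normalize by $\int Y_ew_e'\,ds\,d\theta=0$. For $k=0$, take zero Cauchy data at $s=0$. Beyond the support, this solution is a combination of $\tanh s$ and $s\tanh s-1$.

Thus $w'_e$ and $b_e$ are $\tilde O(1)$ for $|x|\le2d^{2/3}$. From now on we measure normal displacements on each $M_i$ in the upward direction. On the gluing annulus in $M_i$,
\[
w_e'=\alpha_{ie}+\beta_{ie}\log|x|+\tilde O(d^{1/6}),\qquad \alpha_{ie},\ \beta_{ie}=\tilde O(1).
\]

\emph{Sheets.} Project $u''$ to $S_{t_i}$, and solve $\mc L_{t_i}w_i''=u''/r^2+\text{const}$ with $\int w_i''=0$. By \eqref{eq:green}, both $w_i''$ and the constant are $\tilde O(1)$. Interior estimates give $w_i''-w_i''(q_e)=\tilde O(d^{1/12})$ for $|x|\le2d^{11/12}$.

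\emph{Matching.} Consider the Jacobi fields of the catenoid that come from vertical translation and from dilation. On the gluing annulus in $M_i$ they equal $1$ and $-\epsilon_{ie}(\log(2|x|/\tau_e)-1)$, up to errors of size $L^Cd^{2/3}$. Add $h_e$ times the first and $\dot\tau_e$ times the second to $w'_e$, and call the result $\hat w_e$. Put
\[
\hat w_i=w_i''+2\pi\sum_ek_{ie}G_{t_i}(\cdot,q_e),\qquad k_{ie}=\epsilon_{ie}\dot\tau_e-\beta_{ie}.
\]
The logarithmic terms of $\hat w_e$ and $\hat w_i$ then agree. The constant terms agree if, for both sheets $i$ at $e$,
\[
\alpha_{ie}+h_e-\epsilon_{ie}\dot\tau_e\big(\log(2/\tau_e)-1\big)=w_i''(q_e)+\sum_{e'}k_{ie'}\hat G^i_{ee'} .
\]
Eliminating $h_e$ leaves $\mathsf B\dot\tau=\tilde O(1)$. By \eqref{eq:B} this has a solution with $\dot\tau_e,h_e=\tilde O(1)$.

Let $\chi$ be a cutoff function that rises from $0$ to $1$ on $d^{11/12}\le|x|\le2d^{11/12}$. Define $w=\hat w_e+\chi\,(w_i''-w_i''(q_e))$ inside the gluing annuli and $w=\hat w_i$ outside them. On the annuli the two expressions differ by $\tilde O(d^{1/6})$, and we interpolate.

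At scale $r$, the coefficients of $r^2\mc L$ differ by at most $CL^Cd^{1/12}$ from those of the catenoid where $r\le2d^{2/3}$, and from those of $r^2\mc L_{t_i}$ where $r\ge d^{11/12}$. Replacing the constants in the sheet equations by multiples of $Z_i$ costs $\tilde O(d^{4/3})$. Hence the total error is $\tilde O(d^{1/12})$. Finally $\int Z_iw=\tilde O(d)$. We remove this by subtracting a multiple of $Z_i$, at a further cost $\tilde O(d)$. For $d_*$ small the error is at most $\omega_i/2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:reduce}}
Let $M_w$ be the normal graph of $w$ over $M$, and let $H(w)$ be its mean curvature. At scale $r$, the remainder $r^2(H(w)-H-\mc Lw)$ is bounded by $CL^C\|w\|^2/r$, with the corresponding Lipschitz estimate. By \eqref{eq:H}, Lemma \ref{lem:linear} and the contraction principle, there is a unique small $w$ satisfying \eqref{eq:orth} and
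\begin{equation}\label{eq:proj}
H(w)=\sum a_iZ_i+\sum\tau_e^{-2}b_e\cdot Y_e ,
\end{equation}
and $w$, $a_i-\kappa_i$ and $b_e$ are at most $CL^Cd^{4/3}$. The solution depends smoothly on $\xi$. Differentiate \eqref{eq:orth} and \eqref{eq:proj} once or twice, remove the inhomogeneous terms in \eqref{eq:orth} with multiples of $Z_i$ and $Y_e$, and apply Lemma \ref{lem:linear} with the weights $L_i^Cd_i^{4/3}\bar v_i^{\,j}$. This gives $w=O^*(d^{4/3})$. Since $w=o(\tau)$ in the scaled $C^1$ norm, $M_w$ is embedded.

Define $F=\Area(M_w)$ and $W=F-\sum A(t_i)$. By \eqref{eq:orth}, $\int Hw=\int(H-\sum\kappa_iZ_i)w$. Also $\int_{M_i}r^{-2}\le CL$. So passing from $M$ to $M_w$ changes the area by $\sum O^*(d_i^{8/3})$. Hence
\[
W=W_0+\mc R,\qquad W_0=\pi\sum_e\tau_e(\varphi_ed_e-\tau_e),\qquad \mc R=\sum_iO^*(d_i^{7/3}).
\]
Using \eqref{eq:adm1} and summing a geometric series, we obtain
\begin{equation}\label{eq:R}
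|\nabla^j\mc R(v,\dots,v)|\le C\sum_id_i^{9/4}|v|_i^j,\qquad j=0,1,2 .
\end{equation}
In particular (2) holds.

Equation \eqref{eq:match} says that $\tau$ is a critical point of
\[
\mc K(\tau,\xi)=2\pi\sum_e\tau_e\Big(\varphi_ed_e-\tau_e\log\frac2{\tau_e}-\frac{\tau_e}2\Big)-\pi\langle\Gamma\tau,\tau\rangle .
\]
The critical value is $W_0$, and $\partial_\tau^2\mc K=-2\pi\mathsf B$. Therefore
\[
dW_0=\partial_\xi\mc K,\qquad \nabla^2W_0(v,v)=\nabla_\xi^2\mc K(v,v)+\frac1{2\pi}\big\langle\mathsf B^{-1}\partial_\tau\partial_v\mc K,\ \partial_\tau\partial_v\mc K\big\rangle .
\]
By \eqref{eq:green}, the derivatives of $\Gamma$ in the heights are bounded. Together with \eqref{eq:R}, this gives (3). The singular part of $-\pi\langle\Gamma\tau,\tau\rangle$ along the short edges is $W_{\log}$. The rest of $\mc K$ has gradient $O(\tau^2L)$ and Hessian $O(\tau^2L^2)$ in the positions. For $v$ as in (4), the last term in $\nabla^2W_0$ is at most $C(d+\tau/\ell)^2|v|^2/L$. Together with \eqref{eq:R}, this gives (4).

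It remains to prove (1). Let $V$ be the normal velocity of $M_w$ in the direction $v$. We claim that, for a fixed constant $c_0>0$,
\begin{equation}\label{eq:pair}
\Big|\int Z_iV-\dot t_i\int_{S_{t_i}}\varphi\Big|\le CL^Cd^{4/3}\bar v,\qquad \Big|\tau_e^{-2}\int Y_eV-c_0\dot q_e\Big|\le CL^Cd^{1/3}\bar v .
\end{equation}
For the graph $z_i=n_i$, the upward normal velocity times the area element is $\dot t_i\varphi\,dA_{t_i}+\partial_v(n_i\,dA_{t_i})$. Here the derivative is taken at a fixed point of $S$. The second term has integral zero and is at most $CL^C(d/r)\bar v$. The cutoff removes an area $O(d^{4/3})$, and $w$ contributes a density at most $CL^C(d^{4/3}/r)\bar v$. This proves the first estimate. On $\spt Y_e$, the function $V$ is the sum of the normal component of $\dot q_e$, a rotationally symmetric function, and an error at most $CL^Cd^{1/3}\bar v$. This proves the second.

In the norm $\|v\|=\max(|\dot t_i|/d_i,|\dot q_e|)$ we have $\bar v\le C\|v\|$. So by \eqref{eq:pair} the linear map $v\mapsto(\int Z_iV,\ \tau_e^{-2}\int Y_eV)$ is a small perturbation of an invertible diagonal map, and is invertible. At a critical point of $F$ we have $\int H(w)V=0$ for all $v$. By \eqref{eq:proj}, all $a_i$ and $b_e$ vanish. Thus $M_w$ is minimal. \qed

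\section{Min-max theory for the reduced area}\label{sec:reduced}

\subsection{A constrained min-max lemma}
Let $\mc P=\{\psi_j\ge0\text{ for all }j\}$ be a compact subset of a manifold, defined by finitely many smooth functions. Give each constraint a sign $s_j$. We call it an \emph{entrance} if $s_j=1$ and an \emph{exit} if $s_j=-1$. A constraint is \emph{active} where it vanishes. Assume:
\begin{equation}\label{eq:CQ}
\text{at each point of $\mc P$, if }\sum_{\rm active}\mu_js_j\,d\psi_j=0\text{ with all }\mu_j\ge0,\text{ then all }\mu_j=0 .
\end{equation}

\begin{lemma}\label{lem:KKT}
Let $F$ be smooth near $\mc P$, and let $\mc Z\subset\mc P$ be a closed set on which $F\ge\alpha$ and no exit is active. Let $Q$ be a $k$-disc, and let $\sigma:(Q,\partial Q)\to(\mc P,\mc P\setminus\mc Z)$ represent a nonzero homology class. Suppose that no entrance is active on $\sigma(Q)$, that no exit is active on $\sigma(\operatorname{int}Q)$, and that $F\le\alpha'<\alpha$ at the points of $\sigma(\partial Q)$ where no exit is active. Then there are $\xi\in\mc P$ and multipliers $\mu_j\ge0$, zero for inactive constraints, such that:
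\begin{enumerate}
\item $\alpha\le F(\xi)\le\max F\circ\sigma$, and $\xi$ is a critical point of the Lagrangian $F-\sum\mu_js_j\psi_j$.
\item Let $E$ be a subbundle of the tangent bundle near $\xi$. Let $\ell_1,\dots,\ell_N$ be smooth functions such that, near $\xi$, the differentials of the constraints active at $\xi$ vanish on $E'=E\cap\bigcap\ker d\ell_l$. If the Hessian of the Lagrangian is negative definite on $E'_\xi$, then $\operatorname{rank}E-N\le k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scale so that $\psi_j\le1$. On the set where all $\psi_j>0$, consider $F_\eps=F-\eps\sum s_j\log\psi_j$. Add $\sum\psi_j^{-2}d\psi_j^2$ to the metric, which makes it complete. By \eqref{eq:CQ}, near each boundary point there is a vector field $X$ with $s_jd\psi_j(X)\ge1$ for the constraints active at that point. Testing with $X$ shows that $|\nabla F_\eps|$ is bounded below near the boundary. So $F_\eps$ satisfies the Palais--Smale condition.

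We have $F_\eps\ge\alpha-C\eps$ on $\mc Z$ and $F_\eps\circ\sigma\le F\circ\sigma+C\eps$. For small $\eps$, we also have $F_\eps\circ\sigma<(\alpha+\alpha')/2$ near $\partial Q$. Restrict $\sigma$ to a slightly smaller disc. Every map homotopic to it relative to the boundary meets $\mc Z$. Min-max over this class gives a critical point $\xi_\eps$ of index at most $k$ \cite{LS}, with $\alpha-C\eps\le F_\eps(\xi_\eps)\le\max F\circ\sigma+C\eps$.

By \eqref{eq:CQ}, the numbers $\mu_j^\eps=\eps/\psi_j(\xi_\eps)$ stay bounded as $\eps\to0$. In particular $\eps\log\psi_j(\xi_\eps)\to0$, and a subsequential limit satisfies (1). Finally,
\[
\nabla^2F_\eps=\nabla^2F-\sum\mu_j^\eps s_j\nabla^2\psi_j+\eps\sum s_j\psi_j^{-2}d\psi_j^2 .
\]
The last sum tends to zero on $E'_{\xi_\eps}$. This space has dimension at least $\operatorname{rank}E-N$, and its limits lie in $E'_\xi$. This proves (2).
\end{proof}

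\subsection{The range of heights and the number of sheets}
Fix $t^*\in P$. Since $A''(t^*)=0$, we have $0\le A^*-A(t)\le C|t-t^*|^3$. For small $\delta>0$, let $J(\delta)$ be the closure of the component of $\{A>A^*-\delta\}$ that contains $P$. These intervals shrink to $P$ as $\delta\to0$. Both ends of $J(\delta)$ are at distance at least $c\delta^{1/3}$ from $t^*$. Interpolating between $|A-A^*|\le\delta$ and the bound for a high derivative of $A$ gives
\begin{equation}\label{eq:LK}
|A^{(j)}|\le C\delta^{0.999}|J(\delta)|^{-j}\quad\text{on }J(\delta),\qquad j=1,2 .
\end{equation}

From now on $\delta\to0$. Put $\delta_j=\delta^{1-j/100}$ for $j=0,1,2$. On each side of $P$, \emph{zone $j$} is the closed interval between the ends of $J(\delta_{j-1})$ and $J(\delta_j)$. A zone is \emph{steep} if $A'$ has no zero in it. We choose $k\in\{1,2\}$ and an interval $J=[t_-,t_+]$ as follows.
\begin{itemize}
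\item If zone 1 is steep on both sides, let $k=1$ and $J=J(\delta_1)$. Call both of these zones \emph{flanks}.
\item Otherwise let $k=2$. On each side, end $J$ at a zero of $A'$ in zone 1 if there is one, and failing that at a zero in zone 2. If both zones are steep, which happens on at most one side, end $J$ at the end of $J(\delta_2)$ and call zone 2 a flank.
\end{itemize}
Then $J(\delta)\subset J\subset J(\delta_k)$. Each end of $J$ is either a zero of $A'$ or the outer end of a flank. If there is a flank, then the complement $J_0$ of the flanks in $J$ lies in $J(\delta_{k-1})$.

Put $D=|J(\delta_k)|$. On each flank, multiply $A'$ by a cutoff function that vanishes at the outer end and equals $1$ beyond distance $c\delta_k^{0.001}D$ from it. By \eqref{eq:LK}, for small $c$ the function $A$ varies by at most $\delta_k/4$ in these \emph{modified regions}. Integrating, we get a function $\tilde A$ that equals $A$ outside the modified regions. It is monotone and at most $A^*-\delta$ on each flank. On $J$ it satisfies $A^*-\delta_k\le\tilde A\le A^*$ and
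\begin{equation}\label{eq:At}
\tilde A'(t_\pm)=0,\qquad |\tilde A'|\le C\delta_k^{0.999}/D,\qquad |\tilde A''|\le B:=C\delta_k^{0.998}/D^2 .
\end{equation}
We take
\[
m=\lceil D\,\delta^{-0.52}\rceil .
\]
Since $c\delta_k^{1/3}\le D\le C$ and $\delta_k\le\delta^{0.98}$,
\begin{equation}\label{eq:m}
m\ge c\delta^{-0.18},\qquad m\delta_k\to0,\qquad BD\le C\delta_k^{0.66},\qquad mB\to0 .
\end{equation}

\subsection{A $(\fg+2)$-parameter family of stacks}
Let $\mc P$ be the compact set of admissible configurations with
\[
t_1\ge t_-,\qquad t_m\le t_+,\qquad t_m-t_1\ge m^{-6}.
\]
Put $\tilde F=\sum\tilde A(t_i)+W$. On $\mc P$ we have $d_i\ge K^{-m}m^{-7}$. Hence $L_i\le Cm$, and by \eqref{eq:m}
\begin{equation}\label{eq:BL}
\max_iBL_i\to0 .
\end{equation}
We write the constraints \eqref{eq:adm2} as $\log(\ell_{ee'}L_i^3)\ge0$ and $\log(\ell_{ee'}L_i^4)\ge0$, smoothing these functions away from their zero sets. The twin constraints are exits. All other constraints are entrances.

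\begin{lemma}
Condition \eqref{eq:CQ} holds on $\mc P$.
\end{lemma}

\begin{proof}
Consider the $q$-components of a relation. They say that a system of forces is in equilibrium at every neck, where active ordinary edges push their ends apart and active twin edges pull their ends together. The first neck has only one edge, so that edge carries no force. The same then holds for the following edges, until we reach a neck $q_-$ followed by twins $p,p'$ and then by a neck $q_+$.

Suppose that the edges $q_-p$ and $q_-p'$ carry force. Then $q_-$ is the midpoint of $p$ and $p'$, so the twin constraint is inactive. Equilibrium at $p$ and $p'$ then places $q_+$ both beyond $p$ and beyond $p'$, as seen from $q_-$. This is impossible. So these two edges carry no force. Suppose next that the twin edge carries force, so that it has length $L^{-4}$. Then $q_+$ lies at distance about $L^{-3}$ on the ray from $p$ through $p'$, and also on the ray from $p'$ through $p$. This is again impossible. Hence none of the five edges carries force, and we continue up the stack.

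Thus all multipliers of \eqref{eq:adm2} vanish. The remaining constraints are affine in $t$, and they all hold strictly at a suitable equally spaced configuration. So their multipliers vanish too.
\end{proof}

Identify $S$ with $\mb C\cup\{\infty\}$. For twins $p,p'$ with neighbors $q_\pm$, the cross-ratio
\[
\frac{(q_--p')(q_+-p)}{(q_--p)(q_+-p')}
\]
is a continuous function $\mc P\to\mb C\setminus\{0\}$. By \eqref{eq:adm2}, it equals $1+O(1/L)$ where the twin constraint is active. Let $\mc Z\subset\mc P$ be the set where $t_1=t^*-m^{-4}$, $t_m=t^*+m^{-4}$, and all $\fg$ cross-ratios are negative real numbers. No exit is active on $\mc Z$. On $\mc Z$ some gap is at least $m^{-5}$. By Proposition \ref{prop:reduce}(2),
\begin{equation}\label{eq:lower}
\tilde F\ge mA^*-Cm^{-11}+c\,\frac{m^{-10}}{\log m}\ge\alpha:=mA^*+m^{-11}\qquad\text{on }\mc Z .
\end{equation}

We now define the family $\sigma$. The heights are equally spaced, and $(t_1,t_m)$ ranges over the triangle given by $t_1,t_m\in J(\delta/2)$ and $t_m-t_1\ge2m^{-6}$. The single necks are placed alternately at $0$ and $\infty$. Each pair of twins is placed at $1$ and $e^{i\vartheta}$, where $\vartheta$ ranges over the largest interval about $\pi$ on which the twin constraint holds. The parameter space $Q$ is a $(\fg+2)$-disc.

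Consider the map $\mc P\to\mb R^2\times(S^1)^{\fg}$ that records $t_1$, $t_m$ and the arguments of the cross-ratios. The set $\mc Z$ is the preimage of one point. The composition of this map with $\sigma$ is an embedding, and that point lies in the interior of its image because $m^{-4}=o(\delta^{1/3})$. So $\sigma$ represents a nonzero class in $H_{\fg+2}(\mc P,\mc P\setminus\mc Z)$.

On $\sigma(Q)$ we have $W\le C(t_m-t_1)^2/m\le CD^2/m\le Cm\delta^{1.04}$. Where $t_m-t_1=2m^{-6}$, it follows that $\tilde F\le\alpha':=mA^*+m^{-12}$. Where $t_1$ or $t_m$ is an end of $J(\delta/2)$, estimate \eqref{eq:LK} shows that at least $c\delta^{0.001}m$ of the heights satisfy $A(t_i)\le A^*-\delta/4$. There
\[
\tilde F\le mA^*-cm\delta^{1.001}+Cm\delta^{1.04}\le\alpha' .
\]
Lemma \ref{lem:KKT} therefore gives a point $\xi\in\mc P$, with multipliers, such that
\begin{equation}\label{eq:value}
mA^*+m^{-11}\le\tilde F(\xi)\le mA^*+C/m .
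\end{equation}

\subsection{Proof of Theorem \ref{thm:peak}}
We show that, for small $\delta$, no constraint is active at $\xi$ and no height lies in a modified region. Then $\xi$ is a critical point of $F$, and the theorem follows from Proposition \ref{prop:reduce}(1) and \eqref{eq:value}.

By \eqref{eq:value}, $m^{-11}\le W\le m\delta_k+C/m$. Hence $\max d_i\to0$ and $t_m-t_1>m^{-6}$. So the corresponding constraints are inactive.

For an edge of length at most $1/L$, with multiplier $\mu_{ee'}$, define its \emph{force} by
\[
T_{ee'}=\frac{2\pi\tau_e\tau_{e'}+\mu_{ee'}}{\ell_{ee'}}\quad\text{(ordinary)},\qquad T_{ee'}=\frac{4\pi\tau_e\tau_{e'}+\mu_{ee'}}{\ell_{ee'}}\quad\text{(twin)}.
\]
Longer edges have force zero. Ordinary edges push and twin edges pull. By Proposition \ref{prop:reduce}(4), the resultant at each neck is $O(\tau^2L)$. An ordinary edge with nonzero force has length
\begin{equation}\label{eq:len}
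\ell_{ee'}=\max\big(2\pi\tau_e\tau_{e'}/T_{ee'},\ L_i^{-3}\big).
\end{equation}

\medskip\noindent\textbf{Step 1.} \emph{An edge joining two single necks has force less than $\tau^2L^2$. In particular its constraint is inactive.}

Suppose not. The edge belongs to a string of $N=\fg+10$ consecutive edges between single necks. By equilibrium, all their forces agree up to a factor $1+o(1)$. By \eqref{eq:len}, their lengths $\ell_1,\dots,\ell_N$ are comparable to one number $\ell\le CL^{-2}$. Their forces $T_l$ are comparable to one number $T\ge c\tau^2/\ell$.

Let $E$ consist of the variations $v=(v_1,\dots,v_{N-1})$ of the interior necks of the string, and put $v_0=v_N=0$. Suppose that $v$ preserves every $\ell_l$ to first order. In normal coordinates, $v_l-v_{l-1}$ is then perpendicular to the $l$-th edge, up to $o(|v|)$. By Proposition \ref{prop:reduce}(4), the Hessian of the Lagrangian on $v$ is
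\[
-\sum_{l=1}^N\frac{T_l}{\ell_l}|v_l-v_{l-1}|^2+o\Big(\frac T\ell\Big)|v|^2\le-c\,\frac T\ell\,|v|^2 .
\]
Since $\operatorname{rank}E-N=\fg+8>\fg+2$, this contradicts Lemma \ref{lem:KKT}(2).

\medskip\noindent\textbf{Step 2.} \emph{Let $p,p'$ be twins in gap $i$, with neighbors $q_\pm$. Suppose that the constraint of one of the five edges among them is active. Then the five multipliers are $O(\tau^2)$, and}
\begin{equation}\label{eq:half}
\min(f_{i-1},f_{i+1})\le(\tfrac12+o(1))f_i .
\end{equation}

Let $T$ be the largest force of the four ordinary edges. An active edge has force at least $c\tau^2L^3$, so equilibrium at $p$ gives $T\ge c\tau^2L^3$. Call $q\in\{q_-,q_+\}$ \emph{loaded} if $qp$ or $qp'$ has force at least $T/\sqrt L$.

By Step 1, the two forces at a loaded $q$ are equal and opposite up to a relative error $o(1)$. Hence both edges are short, the angle $pqp'$ is $\pi-o(1)$, and
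\[
\ell_{pp'}=(1+o(1))(\ell_{pq}+\ell_{p'q})\ge L^{-3}.
\]
At least one of $q_\pm$ is loaded, so the twin multiplier vanishes. A loaded neighbor pushes $p$ almost directly away from $p'$. An unloaded one exerts a force $o(T)$. So equilibrium at $p$ gives
\[
T\le(1+o(1))\,4\pi\tau_p\tau_{p'}/\ell_{pp'} .
\]
Each ordinary multiplier is at most $CTL^{-3}\le C\tau^2$. For a loaded $q$ we also obtain
\[
2\pi\tau_q(\tau_p+\tau_{p'})\le T(\ell_{pq}+\ell_{p'q})\le(1+o(1))\,\pi(\tau_p+\tau_{p'})^2 .
\]
The values of $\varphi$ at $p$, $p'$ and $q$ agree up to $o(1)$. This proves \eqref{eq:half}.

\medskip\noindent\textbf{Step 3.} \emph{No constraint is active.}

By Steps 1 and 2, all edge multipliers are $O(\tau^2)$. So the height derivatives of the edge terms in the Lagrangian can be absorbed into $f_i$ and $\rho_i$ without affecting Proposition \ref{prop:reduce}(3). For adjacent gaps $i,j$, let $\mu_{ij}$ be the multiplier of $Kd_i-d_j\ge0$. Put
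\[
y_i=f_i-K\sum_j\mu_{ij}+\sum_j\mu_{ji},\qquad 1\le i\le m-1 .
\]
Let $-y_0\ge0$ and $-y_m\ge0$ be the multipliers of $t_1\ge t_-$ and $t_m\le t_+$. Put $f_0=f_m=0$. Criticality in the heights reads
\begin{equation}\label{eq:y}
y_i-y_{i-1}=\tilde A'(t_i)+\rho_i,\qquad 1\le i\le m .
\end{equation}
Since $f_i\asymp d_i/L_i$, it follows from \eqref{eq:At} and \eqref{eq:BL} that
\begin{equation}\label{eq:yy}
|y_{i+1}-2y_i+y_{i-1}|\le o(1)f_i,\qquad 1\le i\le m-1 .
\end{equation}

Call gap $i$ \emph{low} if $d_j=Kd_i$ for an adjacent gap $j$. In that case $f_j\ge10f_i$, by the choice of $K$. If $i$ is not low, then $y_i\ge f_i$. The largest gap is not low.

Let $b$ be the first gap that is not low. Then $d_j=K^{j-b}d_b$ for $j\le b$. If $t_1=t_-$, then \eqref{eq:At} gives $|\tilde A'(t_j)|\le Bd_j=o(f_j)$ for $j\le b$. Summing \eqref{eq:y} gives $y_0\ge(1-o(1))f_b>0$, which is false. Thus $t_1>t_-$, and likewise $t_m<t_+$. So $y_0=y_m=0$.

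Suppose that $a<i<b$ is a maximal nonempty run of low gaps, where $0\le a<b\le m$. Then $y_a\ge f_a$ and $y_b\ge f_b$. Moving repeatedly from $i$ to a neighbor $K$ times larger leads monotonically to $a$ or to $b$. Hence
\begin{equation}\label{eq:geom}
f_i\le\max\big(10^{a-i}f_a,\ 10^{i-b}f_b\big).
\end{equation}
The Dirichlet Green's function of the second difference on $[a,b]$, evaluated at $(i,j)$, is at most $\min\{(j-a)(b-i),(i-a)(b-j)\}/(b-a)$. So \eqref{eq:yy} and \eqref{eq:geom} give
\[
y_i\ge(1-o(1))\frac{(b-i)f_a+(i-a)f_b}{b-a}\ge\frac12\Big(\frac{f_a}{1+i-a}+\frac{f_b}{1+b-i}\Big)>f_i
\]
throughout the run. But at the smallest gap $i$ of the run all $\mu_{ji}$ vanish, so $y_i\le f_i$ there. This contradiction shows that no gap is low. Hence $y=f$.

Finally, let $i$ be a gap with twins. The sequence $f$ is positive on $[i-10,i+10]$, and by \eqref{eq:yy} it is affine there up to $o(f_i)$. So $f_{i\pm1}\ge(\frac9{10}-o(1))f_i$. This rules out \eqref{eq:half}, and hence no edge constraint is active.

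\medskip\noindent\textbf{Step 4.} \emph{No height lies in a modified region.}

Equation \eqref{eq:y} now gives, for $1\le i\le m-1$,
\begin{equation}\label{eq:f}
f_i-f_{i-1}=\tilde A'(t_i)+O(f_id_i),\qquad |f_i^2-f_{i-1}^2|\le C\big(|\tilde A'(t_i)|f_i+f_i^2d_i\big).
\end{equation}
We have $f_i\le d_i$ and $\sum_{i<m} d_i\le D\le C$. By Gronwall's inequality and \eqref{eq:At}, $f_i^2\le C\delta_k^{0.999}$. Therefore
\[
W\le CD\max f_i\le CD\delta^{0.489}=o(m\delta).
\]
Since $\tilde F(\xi)>mA^*$, only $o(m)$ of the heights lie in flanks.

Suppose that $t_1$ lies in the modified region at $t_-$. The case of $t_m$ and $t_+$ is symmetric. Let $t_j$ be the last height in this flank, so $j<m$. As $\tilde A'\ge0$ on the flank, \eqref{eq:f} gives
\[
\max_{i\le j}f_i\le Cf_j,\qquad \sum_{i\le j}\tilde A'(t_i)\le Cf_j .
\]
In particular $d_i\le Cf_j\log(1/f_j)$ for $i\le j$. Between $t_1$ and the inner end of the flank, $\tilde A$ increases by at least $\delta_k/2$. Hence
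\[
\frac{\delta_k}2\le\sum_{i\le j}d_i\big(\tilde A'(t_i)+Bd_i\big)\le Cf_j\log(1/f_j)\,\big(f_j+\delta_k^{0.66}\big).
\]
It follows that $f_j^2\ge\delta_k^{1.001}$.

Since there is a flank, $J_0\subset J(\delta_{k-1})$. By \eqref{eq:LK},
\[
\sum_{t_i\in J_0}|A'(t_i)|f_i\le\sup_{J_0}|A'|\,\big(|J_0|+\max f_i\big)\le C\delta_{k-1}^{0.999}+C\delta_k^{1.15}=o(\delta_k^{1.001}).
\]
Gronwall's inequality applied to \eqref{eq:f} now gives $d_i^2\ge f_i^2\ge c\delta_k^{1.001}\ge\delta$ whenever $t_i\in J_0$ and $i<m$. So $J_0$ contains at most $1+D\delta^{-1/2}=o(m)$ heights. Together with the flanks, this accounts for only $o(m)$ of the $m$ heights, a contradiction. This completes the proof of Theorem \ref{thm:peak}. \qed

\section{Existence of a peak or a core}\label{sec:final}

\begin{proposition}\label{prop:dichotomy}
Every Riemannian three-sphere contains a degenerate peak or a core.
\end{proposition}

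\begin{proof}
Assume that there is no degenerate peak. We use the foliations of Section \ref{ss:stable}.

\medskip\noindent\textbf{Case I.} \emph{For some degenerate stable sphere $S_0$ and some choice of side, $A'$ takes both signs on every interval $(0,\eps)$.}

Arbitrarily close to $0$ there are $0<u_1<u_2<u_3<u_4$ at which $A'$ has signs $-,+,-,+$. Let $t^*$ be a maximum point of $A$ on $[u_2,u_3]$. If $A''(t^*)=0$, the component of the set of maximum points containing $t^*$ would be a degenerate peak. So $A''(t^*)<0$.

Let $u<t^*<u'$ be the adjacent zeros of $A'$, and put $N=S\times[u,u']$. The leaves provide the collars required in Definition \ref{def:core}. If $u_4$ is small, the curvature estimate shows that any stable minimal sphere in $N$ is a small graph over $S_0$, and hence a leaf. The only minimal leaf in the interior of $N$ is $S_{t^*}$, which is unstable. So $N$ is a core.

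\medskip\noindent\textbf{Case II.} \emph{Near every degenerate stable sphere, $A$ is monotone on each side.}

Call a closed ball $B$ \emph{trapping} if $\partial B$ is a stable minimal sphere and one of the following holds: $\partial B$ is strictly stable, or $\partial B=S_0$ is degenerate and $A$ is nondecreasing and nonconstant on $[0,\eps]$ for all small $\eps$, with $t$ increasing outward. We make three observations.

(a) No plateau is a peak. So at one end of each plateau, $A$ increases away from the plateau. That end bounds a trapping ball containing the plateau.

(b) A plateau with a leaf outside a trapping ball $B$ lies entirely outside $B$. Otherwise the first leaf to touch $\partial B$ would coincide with it, and $A$ would be constant just outside $B$.

(c) By the curvature estimate, a domain of sufficiently small volume bounded by stable minimal spheres is fibered by short segments with both ends on its boundary, nearly perpendicular to it. A ball has no such fibration. So trapping balls have volume bounded below. Likewise, if two disjoint stable spheres enclose a small volume, each is a small graph over the other.

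Let $\Omega$ be the complement of finitely many disjoint trapping balls. We claim that if $\Omega$ contains a trapping ball, then it contains a maximal one. By Zorn's lemma it suffices to find an upper bound for a strictly increasing sequence $B^1\subset B^2\subset\cdots$ of trapping balls in $\Omega$.

Their boundaries are disjoint, and their volumes converge. By (c), $\partial B^l$ converges smoothly to a stable minimal sphere $S_0$. This sphere is degenerate, being a limit of other minimal spheres. So for large $l$, $\partial B^l$ is a leaf $S_{t_l}$ of its foliation, with $t_l\uparrow0$. As the $B^l$ are trapping, the hypothesis of Case II shows that $A$ is nondecreasing and nonconstant on $[-\eps,0]$ for all small $\eps$. In particular $S_0$ is not a component of $\partial\Omega$, so $S_0\subset\Omega$ by the maximum principle. Moreover $S_0$ is the left end of its plateau, and $A$ does not increase away from the plateau there. By (a) and (b), the right end bounds a trapping ball in $\Omega$ that contains every $B^l$. This proves the claim.

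Now choose a maximal trapping ball $B_1$, then a maximal trapping ball $B_2$ in its complement, and so on for as long as possible. By (c), the process stops after finitely many steps, possibly zero. Let $N$ be the complement of the interiors of the chosen balls.

Suppose that the interior of $N$ contains a stable minimal sphere. By (a) and (b), it then contains the boundary of a trapping ball $B$. Each $B_i$ is either contained in $B$ or disjoint from it. If all are disjoint from $B$, the process had not stopped. Otherwise the first $B_i$ contained in $B$ was not maximal. So the interior of $N$ contains no stable minimal sphere.

It remains to find the collars. At a strictly stable component of $\partial N$, use the graphs of small multiples of the first eigenfunction. At a degenerate component, use the constant mean curvature leaves. They satisfy $A'\ge0$, and a zero of $A'$ in the interior of $N$ would be a degenerate stable leaf. So $A'>0$ there. Hence $N$ is a core.
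\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $(S^3,g)$ contains a degenerate peak, Theorem \ref{thm:peak} with $\fg=1$ gives infinitely many embedded minimal tori. Otherwise it contains a core by Proposition \ref{prop:dichotomy}, and Theorem \ref{thm:core} gives five.
\end{proof}

\end{document}
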